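\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\FF}{{\mathbb F}_2}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\kk}{{\mathbf k}}
\newcommand{\fF}{{\mathcal F}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\lk}{{\rm lk}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Hilb}{{\rm Hilb}}
\newcommand{\Cox}{{\rm Cox}}
\newcommand{\sm}{{\smallsetminus}}

\begin{document}
\title[The link conjecture for flag spheres]
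{The link conjecture for flag spheres and equivariant gamma-positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chudnovsky and Nevo conjectured that the $\gamma$-vector of a flag homology sphere dominates that of every vertex link or, equivalently, that of every induced homology sphere of codimension one. This conjecture is proven here for homology over $\FF$, and hence for all flag triangulations of spheres, by means of a vanishing theorem for Koszul complexes with noncommuting coefficients. The result is applied to bound $\gamma$-vectors from above, to prove the gamma-positivity of a large class of local $h$-polynomials and to establish the equivariant Gal phenomenon and its local version for general families of reflection group actions.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The $h$-polynomial of a $(d-1)$-dimensional homology sphere $\Delta$ can be written uniquely as
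\[ h(\Delta,t) \ = \ \sum_{i=0}^{\lfloor d/2 \rfloor} \gamma_i(\Delta) \, t^i (1+t)^{d-2i}. \]
A polynomial which has such an expansion with nonnegative coefficients is called \emph{$\gamma$-positive} with center $d/2$. Gal~\cite{Ga05} conjectured that $\gamma(\Delta) \ge 0$ whenever $\Delta$ is flag, thereby strengthening a conjecture of Charney and Davis~\cite{CD95}. Accounts of partial results can be found in~\cite{Ath18, NZ26}.

An equivariant version, in which the $\gamma_i$ become representations of a group acting on $\Delta$, was proposed by Shareshian and Wachs~\cite{SW20}. Using Rees products of posets, Athanasiadis~\cite{Ath20} verified this \emph{equivariant Gal phenomenon} for the Coxeter complex of type $B$, and a local analogue for two triangulations of the simplex. These results depend on explicit generating functions. For general flag spheres, the phenomenon asks for more than Gal's conjecture even when the group is generated by one reflection. If the action is proper, then the mirror is an \emph{equator} $\Delta_0$ of $\Delta$, meaning an induced homology sphere of codimension one, and the sign representation occurs with graded multiplicity
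\[ \tfrac12 \left( h(\Delta,t) - (1+t) h(\Delta_0,t) \right). \]
Thus, one needs the coordinatewise inequality $\gamma(\Delta) \ge \gamma(\Delta_0)$.

Chudnovsky and Nevo~\cite{CN20} conjectured this inequality for all equators. They showed that it is equivalent to its special case for vertex links, known as the Link Conjecture, and verified the latter for iterated edge subdivisions of cross-polytopes. Athanasiadis~\cite{Ath22} gave a third equivalent form, namely the $\gamma$-positivity of the \emph{theta polynomial}
\[ \theta(\Gamma,t) \ = \ h(\Gamma,t) - h(\partial\Gamma,t) \]
of every flag homology ball $\Gamma$ with induced boundary. This polynomial has nonnegative coefficients by a theorem of Stanley~\cite{Sta93}. Unimodality results are derived in~\cite{Ath22} from work of Adiprasito and Yashfe, and $\gamma$-positivity was shown for barycentric subdivisions in~\cite{KMS19}. Our main result proves all three forms of the conjecture. Homology is taken over $\FF$ throughout, so all triangulations of spheres and balls, as well as all integral homology spheres, are included.

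\begin{theorem} \label{thm:main}
Let $\Gamma$ be a $(d-1)$-dimensional flag homology ball whose boundary is an induced subcomplex. Then, $\theta(\Gamma,t)$ is $\gamma$-positive with center $d/2$. Consequently,
\[ \gamma(\Delta) \ \ge \ \gamma(\Delta_0) \]
for every flag homology sphere $\Delta$ and every equator $\Delta_0$ of $\Delta$, in particular for every vertex link.
\end{theorem}

By passing repeatedly to vertex links, one recovers the inequalities of Gal and of Charney and Davis. The theorem also bounds $\gamma$-vectors from above. We will deduce that
\begin{equation} \label{eq:upper}
\gamma_i \ \le \ \frac{\gamma_1 (\gamma_1+4) \cdots (\gamma_1+4i-4)}{i!}
\end{equation}
for flag homology spheres of every dimension. For fixed $i$, this is asymptotic to the bound $\binom{\gamma_1}{i}$ predicted by Nevo and Petersen~\cite{NP11} (see also~\cite{LN17}), which is attained by joins of pentagons.

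Further applications concern triangulations which are \emph{nested}, in the sense that the endpoints of every edge have comparable carriers. All refinements of barycentric subdivisions have this property. For nested flag triangulations we confirm the conjectured $\gamma$-positivity of local $h$-polynomials \cite[Conjecture~5.4]{Ath12} and the conjectured monotonicity of $\gamma$-vectors under subdivision~\cite{Ath12, PRW08}. Combined with the results of~\cite{Ath20, SW20}, this yields the equivariant Gal phenomenon for all invariant nested flag triangulations of the Coxeter complexes of types $A$ and $B$. It also yields the local phenomenon for all such triangulations of the barycentric subdivision of the simplex.

The proof of Theorem~\ref{thm:main} expresses each $\gamma$-coefficient as a limit of normalized Euler characteristics of complexes which have cohomology in one degree only. Several ingredients have precedents. Vanishing theorems with noncommutative coefficients were applied to the Charney--Davis conjecture by Davis and Okun~\cite{DO01}; see~\cite{AOS26} for the use of division rings of characteristic two. Detecting a class by its square in characteristic two is the idea behind the anisotropy theorem of Papadakis and Petrotou~\cite{PP20}. The comparison of a tensor square with a Frobenius pullback goes back to the construction of the Steenrod squares~\cite{SE62} and was recently used in commutative algebra by VandeBogert~\cite{VB26}. Linear forms supported on interior vertices appear in~\cite{Sta93}, and our way of inserting one in a Koszul complex is modeled on~\cite{LPS23}.

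\medskip
\noindent
\textbf{Outline.} Section~\ref{sec:pre} collects background material. Section~\ref{sec:koszul} constructs the algebra and the coefficient modules needed for the proof of Theorem~\ref{thm:main}, which occupies Section~\ref{sec:proof}. Enumerative applications are given in Section~\ref{sec:ineq} and equivariant ones in Section~\ref{sec:equiv}.

\section{Preliminaries}
\label{sec:pre}

This section fixes notation and states the facts about face rings and Koszul algebras which will be used. General references are \cite{BH98, PP05, StaCCA}.

\medskip
\noindent
\textbf{Homology balls and spheres.}
A simplicial complex is \emph{flag} if every set of pairwise adjacent vertices is a face. A $(d-1)$-dimensional complex $\Gamma$ is a \emph{homology sphere} if the link $\lk_\Gamma(F)$ of every face $F$, including the empty one, has the homology of a sphere of dimension $d-1-|F|$. It is a \emph{homology ball} if this holds for the faces outside a $(d-2)$-dimensional homology sphere $\partial\Gamma \subset \Gamma$, while the faces of $\partial\Gamma$ have acyclic links in $\Gamma$. Faces outside $\partial\Gamma$ are called \emph{interior}. For a homology sphere we call all faces interior and set $\theta(\Gamma,t) = h(\Gamma,t)$.

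Let $\fF_d$ consist of the $(d-1)$-dimensional flag homology spheres and flag homology balls with induced boundary. A nonempty face of $\Gamma \in \fF_d$ is interior if and only if it has an interior vertex. The link of $F \in \Gamma$ is an induced subcomplex and belongs to $\fF_{d-|F|}$. Its interior faces are the $F'$ for which $F \cup F'$ is interior in $\Gamma$.

The polynomial $\theta(\Gamma,t)$ is symmetric with center $d/2$; see \cite[Section~3]{Ath22}. Writing it as $\sum_i c_i \, t^i(1+t)^{d-2i}$, we have
\begin{equation} \label{eq:extract}
c_i \ = \ [t^i] \ \frac{(1-t) \, \theta(\Gamma,t)}{(1+t)^{d-2i+1}},
\end{equation}
because $[t^r] \, (1-t)(1+t)^{2r-1} = 0$ for every $r \ge 1$.

\medskip
\noindent
\textbf{Face rings.}
Let $R$ be the face ring of $\Gamma \in \fF_d$ over $\FF$, with variables $x_v$ and irrelevant ideal $\fm$. Let $J$ be the ideal spanned by the monomials whose support is an interior face, so that $J = R$ for spheres. Then,
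\begin{equation} \label{eq:hilb}
(1-t)^d \left( \Hilb(J,t) - t \, \Hilb(R,t) \right) \ = \ (1-t) \, \theta(\Gamma,t).
\end{equation}

The ring $R$ is Cohen--Macaulay of dimension $d$ and $J$ is its graded canonical module \cite[Sections~II.5 and~II.7]{StaCCA}. (The case of a ball follows from that of the sphere obtained by coning its boundary, since $J$ is the annihilator of the new variable.) In particular, $\Hom_R(J,J) = R$. Suppose that $X$ is a bounded complex of finite direct sums of shifted copies of $R$ and $J$, whose cohomology has finite length. Then $H^\nu(X) \cong H^{\nu-d}(H^d_\fm(X))$, so graded local duality gives a natural isomorphism
\begin{equation} \label{eq:duality}
H^\nu(X)^\vee \ \cong \ H^{d-\nu} (\Hom_R(X,J)),
\end{equation}
where $\vee$ denotes the graded dual. The same holds after extending the ground field.

\medskip
\noindent
\textbf{Koszul algebras.}
Let $T$ be a commutative standard graded $\FF$-algebra and let $g$ run through a basis of $T_1$. The quadratic dual $U$ of $T$ has generators $\xi_g$, subject to the relations which express that
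\[ \mu \ = \ \sum_g g \otimes \xi_g \ \in \ T \otimes U \]
has square zero. Given a graded $T$-module $X$ and a $U$-module $M$, multiplication by $\mu$ makes $X \otimes M$ a complex, with $X_j \otimes M$ in degree $j$.

We call $X$ \emph{linear} if ${\rm Tor}^T_p(X,\FF)$ is concentrated in degree $p$ for every $p$. Extensions of linear modules are linear. The algebra $T$ is \emph{Koszul} if $\FF$ is linear, which is the case if the defining ideal of $T$ has a quadratic Gr\"obner basis. We need two facts about a Koszul algebra $T$.

\begin{itemize}
\item[(K1)] Every graded algebra retract of $T$ is a linear $T$-module \cite[Proposition~1.4]{OHH00}.
\item[(K2)] Let $\xi_g$ act on $U^\vee$ by the transpose of left multiplication. Then, $T \otimes U^\vee$ is the minimal free resolution of $\FF$ \cite[Chapter~2]{PP05}. Hence, $H^j(X \otimes U^\vee) = 0$ for all $j > 0$ and all linear $X$.
\end{itemize}

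\section{A Koszul algebra and its generic modules}
\label{sec:koszul}

This section attaches a Koszul algebra to $\Gamma \in \fF_d$ and constructs suitable modules over its quadratic dual. Fix positive integers $m, N$ and set
\[ \Lambda \ = \ \FF[\eta_0,\dots,\eta_d,\zeta_1,\dots,\zeta_N] / (\eta_k^2, \zeta_c^2), \qquad S \ = \ R[y_1,\dots,y_m] \otimes \Lambda. \]
We refer to the $\eta_k$ and $\zeta_c$ as \emph{exterior variables}. A monomial $x^\alpha y^\beta \varepsilon$ of $S$, where $\varepsilon$ is a monomial of $\Lambda$, has \emph{degree} $|\alpha| = \sum_v \alpha_v$ and \emph{weight}
\begin{equation} \label{eq:weight}
\left( \, \#\eta + |\beta| - |\alpha|, \ \ \#\zeta - |\beta| \, \right),
\end{equation}
where $\#\eta$ and $\#\zeta$ count the variables of each kind in $\varepsilon$. Weight spaces are indicated by two subscripts.

Let $K \subseteq S$ be the subalgebra spanned by the monomials for which $x^\alpha \in J$ whenever $\eta_0$ divides $\varepsilon$, and let $T = K_{0,0}$. A basis of $T_1$ consists of the monomials
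\begin{equation} \label{eq:gens}
x_w \eta_0 \ \ (w \text{ an interior vertex}), \qquad x_v \eta_k \ \ (1 \le k \le d), \qquad x_v y_l \zeta_c.
\end{equation}

\begin{lemma} \label{lem:koszul}
The algebra $T$ is standard graded and Koszul. The $T$-modules $K_{a,b}$ and $S_{a+1,b}$ are linear for all $a, b \ge 0$.
\end{lemma}

\begin{proof}
Order the $x_v$ so that interior vertices come first, and consider also the chains $\eta_0 < \cdots < \eta_d < \zeta_1 < \cdots < \zeta_N$ and $1 < y_1 < \cdots < y_m$. The monomials~(\ref{eq:gens}) form a sublattice of the product of these three chains. A monomial of $T$ of degree $j$ has $j$ exterior variables and as many $y$'s as $\zeta$'s. Pad its $y$'s with $1$'s to a list of length $j$ and sort all three lists. This factors the monomial, uniquely, as the product of a multichain in our lattice. Here we have used that every monomial of $J$ of positive degree involves an interior vertex.

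Consider the Hibi relations $gg' - (g \wedge g')(g \vee g')$ for incomparable generators $g, g'$, together with all products $gg'$ which vanish in $T$. For the reverse lexicographic order defined by a linear extension of the lattice, their initial terms are the $gg'$. A product of generators which is divisible by none of these is a multichain with nonzero pairwise products. Since $\Gamma$ is flag, it is a nonzero monomial of $T$, and distinct multichains give distinct monomials. Thus, the relations form a quadratic Gr\"obner basis and $T$ is Koszul.

For a set $\Omega$ of variables among the $\eta_k, y_l, \zeta_c$, let $T^\Omega$ be the quotient of $T$ by the span of all monomials which involve a variable from $\Omega$. This is a retract of $T$, so it is linear by (K1). We will filter $K_{a,b}$ with quotients of this form.

Call the $\eta_k$ and $y_l$ \emph{letters} and order them as $\eta_1 < \cdots < \eta_d < y_1 < \cdots < y_m < \eta_0$. A monomial of $K_{a,b}$ of degree $j$ has $a+j$ letters, counted with multiplicity. Define its \emph{head} as the product of its $a$ smallest letters and its $b+r$ smallest $\zeta$'s, where $r$ is the number of $y$'s among those letters. The head $h$ belongs to $K_{a,b}$, since it can involve $\eta_0$ only if $j=0$. Let $\Omega(h)$ consist of the exterior variables of $h$, the letters smaller than some letter of $h$ and the $\zeta$'s smaller than some $\zeta$ of $h$. The monomials with head $h$ are exactly the products of $h$ with monomials of $T$ which avoid $\Omega(h)$. The product of $h$ with any other monomial of $T$ is zero or has a smaller head, when heads are compared lexicographically, first by their letters and then by their $\zeta$'s. Hence, filtering by heads gives the quotients $T^{\Omega(h)}$.

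The same argument applies to $S_{a+1,b}$ if $\eta_0$ is declared to be the smallest letter. Indeed, $\eta_0$ then belongs to the head whenever it occurs, so the remaining factor lies in $T$.
\end{proof}

Since all generators~(\ref{eq:gens}) have square zero, we have $\mu^2 = \sum_{\{g,g'\}} gg' \otimes [\xi_g,\xi_{g'}]$. Therefore, $U$ is the enveloping algebra of a graded Lie algebra $\fg$ over $\FF$, generated by the $\xi_g$. Tensor products and duals of $U$-modules are formed as usual for Lie algebras.

An \emph{admissible module} is a nonzero finite dimensional vector space $M$ over some field $\kk \supseteq \FF$, with a $\kk$-linear action of $\fg$ such that $\fg_{>r}M = 0$ for some $r$. It is \emph{nilpotent} if it is an iterated extension of trivial modules. For $r \ge 1$ we set
\[ M_r \ = \ M \otimes U/U_{\ge r}. \]
These are admissible iterated extensions of copies of $M$, with natural surjections $\cdots \to M_2 \to M_1 = M$. For $1 \le k \le d$, let $\vartheta_k = \sum_v x_v \otimes \xi_{x_v\eta_k}$ be the coefficient of $\eta_k$ in $\mu$. The $\vartheta_k$ act on $R \otimes M$, and they commute because $\mu^2 = 0$.

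\begin{lemma} \label{lem:generic}
Given a finite collection of finite dimensional graded $T$-modules, there exists an admissible module $M$ over a perfect field $\kk$ such that, for every $X$ in the collection and all $q, r$:
\begin{itemize}
\item[(a)] $M \otimes_\kk M$ is nilpotent;
\item[(b)] $H^q(X \otimes M) = 0$ if $H^q(X \otimes M') = 0$ for some admissible $M'$;
\item[(c)] the map $H^q(X \otimes M_r) \to H^q(X \otimes M)$ is surjective;
\item[(d)] $(R \otimes M)/(\vartheta_1,\dots,\vartheta_d)(R \otimes M)$ is finite dimensional.
\end{itemize}
\end{lemma}

\begin{proof}
For a matrix $A$ over $U$, let $\rk_M(A)$ be the rank of the linear map which $A$ defines between powers of $M$, divided by $\dim M$. By block triangularity, $\rk_{M'}(A) \ge \rk_M(A)$ for every iterated extension $M'$ of copies of $M$. We first show that $\rk_M(A)$ attains a maximum over all admissible $M$.

Fix $r$, a homogeneous basis $e_1,\dots,e_s$ of $\fg/\fg_{>r}$ and a power $\kappa > r$ of two. The elements $z_j = e_j^\kappa$ are central in the domain $U^{(r)} = U(\fg/\fg_{>r})$. By the Poincar\'e--Birkhoff--Witt theorem, $U^{(r)}$ is free of finite rank over the polynomial ring $\FF[z] = \FF[z_1,\dots,z_s]$. Thus, $\DD_r = U^{(r)} \otimes_{\FF[z]} \FF(z)$ is a division ring, as well as an admissible module over $\FF(z)$. The number $\rho_r(A) = \rk_{\DD_r}(A)$ is the rank of $A$ over this division ring, so it is an integer.

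We claim that $\rk_{M'}(A) \le \rho_r(A)$ for every admissible $M'$, over a field $\kk'$, which is annihilated by $\fg_{>r}$. The module $Y = M' \otimes U^{(r)}$ is free of finite rank over $\kk'[z]$, where the $z_j$ multiply the second factor, and $\fg$ acts $\kk'[z]$-linearly. Its fiber at $z=0$ is an iterated extension of copies of $M'$. By semicontinuity of rank, its generic fiber $Y'$ satisfies $\rk_{Y'}(A) \ge \rk_{M'}(A)$. Under the tensor product action, $z_j \in U^{(r)}$ acts on $Y$ as $z_j + z_j|_{M'}$. Hence, a nonzero element of $\FF[z]$ acts by a polynomial matrix whose part of top degree is a nonzero scalar polynomial, and so it is invertible on $Y'$. The action on $Y'$ therefore extends to $\DD_r$. Gaussian elimination over $\DD_r$ gives $\rk_{Y'}(A) = \rho_r(A)$, which proves the claim.

In particular, $\rho_r(A)$ is a bounded, weakly increasing sequence of integers. Choose $r$ so large that it has stabilized for the differentials of all our complexes and for the matrix $(\vartheta_1,\dots,\vartheta_d): R_d^{\oplus d} \otimes U \to R_{d+1} \otimes U$. Let $M$ be obtained from $\DD_r$ by extending scalars to a perfect field. Then, $M$ maximizes the normalized rank of each of these matrices, and (b) follows.

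The same maximum is attained by $M_{r'}$ and by the kernel of $M_{r'} \to M$, for every $r' \ge 2$. Thus, dimensions of cohomology are additive for the corresponding short exact sequence of complexes. Its connecting maps must vanish and (c) follows.

Any assignment of scalars to the $\xi_g$ defines a one-dimensional admissible module. Over an infinite field we may choose these so that $\vartheta_1,\dots,\vartheta_d$ is a linear system of parameters, in which case the quotient in (d) vanishes in degree $d+1$. The same then holds for $M$, which proves (d).

Finally, $z_j$ acts on $M$ as a scalar, so it acts on $M \otimes_\kk M$ as $2z_j = 0$. Since $U^{(r)}/(z_1,\dots,z_s)$ is a finite dimensional connected graded algebra, (a) follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

This section deduces Theorem~\ref{thm:main} from a vanishing result and then proves that result.

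Adjoin variables $f_1,\dots,f_m$ of square zero, degree one and weight $(0,0)$ to $\Lambda$, and call the resulting algebra $\hat\Lambda$. Given $F \in \Gamma$ and $a, b \in \ZZ$, let $P^F_{a,b}$ be the span of the monomials $x^\alpha y^\beta \varepsilon$ of weight $(a,b)$, with $\beta \in \ZZ^m$ and $\varepsilon$ a monomial of $\hat\Lambda$, such that:
\begin{itemize}
\item[$\bullet$] $F \cup {\rm supp}(\alpha)$ is a face of $\Gamma$, and an interior one if $\eta_0$ divides $\varepsilon$;
\item[$\bullet$] $\beta_l \ge 0$, unless $f_l$ divides $\varepsilon$.
\end{itemize}
Weights are still given by~(\ref{eq:weight}), with $|\beta| = \sum_l \beta_l$, and the degree is now $|\alpha| + \#f$. This is a $T$-module, in which monomials for which $F \cup {\rm supp}(\alpha)$ is not a face are set to zero. For an admissible module $M$ we obtain a complex
\[ P^F_{a,b}(M) \ = \ P^F_{a,b} \otimes M, \qquad \partial \ = \ \mu + f_1 + \cdots + f_m. \]
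We omit $F$ from the notation when it is empty.

The $f_l$ define the \v{C}ech complex of $y_1,\dots,y_m$, which is exact in every multidegree $\beta$ having a nonnegative coordinate. Let $C^F_{a,b}$ be the quotient of $P^F_{a,b}$ by the span of the monomials with such $\beta$. Then, $C^F_{a,b}$ is a finite dimensional graded $T$-module and
\begin{equation} \label{eq:PC}
P^F_{a,b}(M) \ \longrightarrow \ C^F_{a,b} \otimes M
\end{equation}
is a quasi-isomorphism, natural in $M$.

\begin{proposition} \label{prop:vanish}
Let $\Gamma \in \fF_d$ and suppose that the integers $a, b$ and $p \ge 0$ satisfy
\begin{equation} \label{eq:range}
2p < d+m, \qquad 2a \le d+1-m, \qquad 2b \le N - mp.
\end{equation}
Then, $H^p(P_{a,b}(M)) = 0$ for some admissible module $M$.
\end{proposition}

\noindent
\emph{Proof of Theorem~\ref{thm:main}}. Let $\Gamma \in \fF_d$ and $0 \le i \le d/2$. Set $m = d-2i+1$ and $N = 2b + m(m+i)$, where $b$ is a large integer. A monomial of $C_{i,b}$ which omits $e$ of the $\eta$'s and has $|\beta| = -m-q$ satisfies
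\[ |\alpha| \ = \ i-e-q, \qquad \#\zeta \ = \ b-m-q, \]
and involves all the $f_l$. Since $e, q \ge 0$, the module $C_{i,b}$ vanishes in degrees larger than $m+i$. On the other hand, (\ref{eq:range}) holds for $a=i$ and all $0 \le p < m+i$. By Proposition~\ref{prop:vanish} and Lemma~\ref{lem:generic}~(b), there is an admissible $M$ for which $C_{i,b} \otimes M$ has cohomology in degree $m+i$ only.

We now compute the Euler characteristic. The monomial $x^\alpha$ ranges over $J$ when $\eta_0$ is present and over $R$ when it is omitted. Using~(\ref{eq:hilb}), we get
\begin{equation} \label{eq:euler}
\sum_{q=0}^i \, (-1)^q \binom{m-1+q}{q} \binom{N}{b-m-q} \ [t^{i-q}] \, (1-t) \, \theta(\Gamma,t) \ \ge \ 0.
\end{equation}
Since $N-2b$ is constant, $\binom{N}{b-m-q} / \binom{N}{b}$ tends to $1$ as $b \to \infty$. In the limit we find that the right-hand side of~(\ref{eq:extract}) is nonnegative. This proves the first statement.

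An equator $\Delta_0$ separates $\Delta$ into two homology balls $\Gamma_1, \Gamma_2$ with common boundary $\Delta_0$; see \cite[Section~2]{CN20}. These are induced subcomplexes and belong to $\fF_d$. Counting faces gives
\[ h(\Delta,t) - (1+t) \, h(\Delta_0,t) \ = \ \theta(\Gamma_1,t) + \theta(\Gamma_2,t) \]
and the second statement follows.
\qed

\begin{example}
For a sphere with $n$ vertices and $i=1$, inequality~(\ref{eq:euler}) reads
\[ (n-d-1) \binom{N}{b-d+1} \ \ge \ (d-1) \binom{N}{b-d}. \]
Its limit is the familiar bound $n \ge 2d$.
\qed
\end{example}

The proof of Proposition~\ref{prop:vanish} requires two lemmas about tensor squares. The complex $P_{a,b}(M)$ is contained in the free module $\tilde P = R[y^{\pm 1}] \otimes \hat\Lambda \otimes M$ over the ring $\tilde R = \kk \otimes R[y^{\pm 1}]$, and $\partial$ extends to an $\tilde R$-linear differential on $\tilde P$. Let $Q(M)$ be the subspace of $\tilde P \otimes_{\tilde R} \tilde P$ spanned by the spaces
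\[ x^\alpha y^\beta \, (\varepsilon \otimes M) \otimes (\varepsilon' \otimes M) \]
of total weight $(2a,2b)$ for which:
\begin{itemize}
\item[$\bullet$] $x^\alpha \in J$ if $\eta_0$ divides $\varepsilon$ or $\varepsilon'$;
\item[$\bullet$] $\beta_l \ge 0$, unless $f_l$ divides $\varepsilon$ or $\varepsilon'$.
\end{itemize}
This subspace is preserved by $\partial \otimes 1$, by $1 \otimes \partial$ and by the involution $\tau$ which exchanges the factors. It is a complex in nonnegative degrees, with differential $\partial_Q = \partial \otimes 1 + 1 \otimes \partial$, and it contains $u \otimes u$ for every $u \in P_{a,b}(M)$.

\begin{lemma} \label{lem:square}
Suppose that $2a \le d+1-m$ and $2b \le N+m$, and that $M$ satisfies conditions {\rm (a)} and {\rm (d)} of Lemma~\ref{lem:generic}. For every $r$ there exists $r' > r$ such that the map $H^q(Q(M_{r'})) \to H^q(Q(M_r))$ is zero for all $q < d+m$.
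\end{lemma}

\begin{proof}
Variables in the second copy of $\hat\Lambda$ will be marked with primes.

\emph{Step 1: removing the $f_l$.} For fixed $\beta$, the variables $f_l, f'_l$ contribute an exact tensor factor if $\beta_l \ge 0$, and one with cohomology spanned by $f_l + f'_l$ if $\beta_l < 0$. Hence, $H^q(Q(M_r)) \cong H^{q-m}(Q')$, where $Q'$ is defined like $Q(M_r)$, but without the $f_l, f'_l$ and with all $\beta_l$ negative. Monomials which leave this range are set to zero. Note that $Q'$ is finite dimensional.

\emph{Step 2: duality.} Define $X$ like $Q'$, but without restricting the first coordinate of the weight. Indexed by the number $\nu$ of exterior variables, $X$ is a bounded complex of finite direct sums of copies of $\kk \otimes R$ and $\kk \otimes J$. On its weight space $Q'$, the degree equals $\nu - 2a - 2b$.

We check that $X$ has cohomology of finite length. Filter it by the number of exterior variables other than $\eta_1,\dots,\eta_d$, and then filter the first factor $M_r$ by copies of $M$. The quotients are direct sums of Koszul complexes of $\vartheta_1,\dots,\vartheta_d$ on $R \otimes M$ or on $J \otimes M$. The former complex has cohomology of finite length by condition (d). Being a bounded complex of free modules, it is split exact away from $\fm$. The same is then true of the latter complex, which is its tensor product with $J$.

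Thus,~(\ref{eq:duality}) applies. We identify the dual of $\Lambda \otimes \Lambda$ with itself, using the coefficient of the product of all variables. We identify the dual of the span of the negative monomials in $y$ with $\FF[y]$, using the coefficient of $(y_1 \cdots y_m)^{-1}$. Multiplication by any variable is self-adjoint for these pairings. Since $\Hom_R(R,J) = J$ and $\Hom_R(J,J) = R$, we obtain isomorphisms
\begin{equation} \label{eq:QD}
H^q(Q(M_r))^* \ \cong \ H^{d+m-q} (D \otimes M_r^* \otimes M_r^*),
\end{equation}
natural in $r$. Here $D$ is spanned by the monomials of $R[y] \otimes \Lambda \otimes \Lambda$ of weight
\[ (2d+2-m-2a, \ \ 2N+m-2b) \]
for which $x^\alpha \in J$ if \emph{both} $\eta_0$ and $\eta'_0$ occur. The differential is
\[ \sum_g g \otimes \xi_g \otimes 1 \ + \ \sum_g g' \otimes 1 \otimes \xi_g, \]
where $g'$ is obtained from $g$ by priming its exterior variable.

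\emph{Step 3: changing variables.} Replace the primed variables with $\bar\eta_k = \eta_k + \eta'_k$ and $\bar\zeta_c = \zeta_c + \zeta'_c$. Since $\eta_0\eta'_0 = \eta_0\bar\eta_0$, the condition which defines $D$ keeps its form. The differential becomes
\[ \sum_g g \otimes (\xi_g \otimes 1 + 1 \otimes \xi_g) \ + \ \sum_g \bar g \otimes 1 \otimes \xi_g. \]
Filtering by the number of barred variables removes the second sum. The associated graded complex is a direct sum of complexes $X' \otimes (M_r^* \otimes M_r^*)$, with differential $\mu$, one for each monomial in the barred variables. If that monomial omits $e$ of the $\bar\eta$'s and $e'$ of the $\bar\zeta$'s, then $X'$ is the space of weight
\[ (d+1-m-2a+e, \ \ N+m-2b+e') \]
in $K$, if $\bar\eta_0$ occurs, and in $S$ otherwise. In the latter case $e \ge 1$. By our assumptions and Lemma~\ref{lem:koszul}, $X'$ is linear in both cases.

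The direct limit of the $M_r^* \otimes M_r^*$ is $(M \otimes_\kk M)^* \otimes U^\vee \otimes U^\vee$. By condition (a), this is an increasing union of iterated extensions of copies of $\kk \otimes U^\vee$. It follows from (K2) that the direct limit of the spaces~(\ref{eq:QD}) is zero for $q < d+m$. Since they are finite dimensional, the proof is complete.
\end{proof}

Fix a basis of $M$. With the monomials of $\hat\Lambda$ it gives an $\tilde R$-basis $\{{\bf e}\}$ of $\tilde P$. Hence, $Q(M)$ has a $\kk$-basis of elements $x^\alpha y^\beta \, {\bf e} \otimes {\bf e}'$, which is permuted by $\tau$. The fixed basis elements are those with ${\bf e} = {\bf e}'$. Since the weight is $(2a,2b)$, both $|\alpha|$ and $|\beta|$ are even for these, and so is the degree.

Let $\Phi^q$ be the span of the fixed basis elements of degree $2q$, let $\pi: Q(M) \to \Phi = \bigoplus_q \Phi^q$ be the coordinate projection and set
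\[ \delta \ = \ \pi \circ (\partial \otimes \partial) \, : \ \Phi^q \ \longrightarrow \ \Phi^{q+1}. \]
Explicitly, if $\partial {\bf e} = \sum \lambda_{{\bf e}'} {\bf e}'$ with $\lambda_{{\bf e}'} \in \tilde R$, then
\begin{equation} \label{eq:delta}
\delta (\lambda \, {\bf e} \otimes {\bf e}) \ = \ \sum \lambda \, \lambda_{{\bf e}'}^2 \, {\bf e}' \otimes {\bf e}'.
\end{equation}
Squaring is a ring homomorphism of $\tilde R$, so $\delta^2 = 0$.

\begin{lemma} \label{lem:descent}
Let $u \in P_{a,b}(M)$ have degree $p$. Suppose that $H^q(\Phi) = 0$ for $q \le p-2$ and that there exist $c_k \in Q(M)$ of degree $2p-k$, for $k \ge 1$, such that
\begin{equation} \label{eq:chain}
u \otimes u \ = \ \partial_Q c_1, \qquad (1+\tau) c_k \ = \ \partial_Q c_{k+1}.
\end{equation}
Then, $\pi(u \otimes u)$ lies in the image of $\delta$.
\end{lemma}

\begin{proof}
Call the elements of the image of $1+\tau$ \emph{norms}. A $\tau$-invariant element is a norm if and only if $\pi$ annihilates it, which is always the case in odd degree. We claim that
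\begin{equation} \label{eq:key}
\tau c = c, \quad \partial_Q c = (1+\tau)c' \quad \Longrightarrow \quad \pi(\partial_Q c') = \delta \pi(c)
\end{equation}
for $c$ of even degree. Write $c = \phi + (1+\tau)c''$, where $\phi = \pi(c)$. Since $\partial_Q \phi = (1+\tau)(\partial \otimes 1)\phi$, the element $c' + (\partial \otimes 1)\phi + \partial_Q c''$ is invariant of odd degree, and hence a norm. Applying $\pi \partial_Q$ to it proves the claim.

We have $c_k = 0$ for $k > 2p$. Suppose that $c_k = 0$ for all $k > \ell$, where $\ell \ge 3$, so that $c_\ell$ is invariant. If $\ell$ is even, then~(\ref{eq:key}) gives
\[ \delta\pi(c_\ell) \ = \ \pi(\partial_Q c_{\ell-1}) \ = \ \pi((1+\tau)c_{\ell-2}) \ = \ 0. \]
Since $\pi(c_\ell) \in \Phi^{p-\ell/2}$ and $\ell \ge 4$, we have $\pi(c_\ell) = \delta\phi$ for some $\phi \in \Phi$. Adding the invariant cocycle $(\partial \otimes \partial)\phi$ to $c_\ell$ preserves~(\ref{eq:chain}) and makes $c_\ell$ a norm. Thus, for either parity of $\ell$ we may assume that $c_\ell = (1+\tau)c$. Replacing $c_{\ell-1}$ with $c_{\ell-1} + \partial_Q c$ and $c_\ell$ with zero again preserves~(\ref{eq:chain}).

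By repeating this step we reach $c_3 = 0$. Then $c_2$ is invariant and~(\ref{eq:key}) gives $\pi(u \otimes u) = \pi(\partial_Q c_1) = \delta\pi(c_2)$.
\end{proof}

\noindent
\emph{Proof of Proposition~\ref{prop:vanish}}. We fix $m, N$ and use induction on $p$, for all $d, \Gamma, a, b$ simultaneously. For $F \in \Gamma$ and $G \subseteq \{1,\dots,m\}$, both of even cardinality, set
\[ a' \ = \ a + \frac{|F| - |G|}{2}, \qquad b' \ = \ b + \frac{|G|}{2}. \]
Let $M$ be given by Lemma~\ref{lem:generic} for the collection of all the $C^F_{a',b'}$.

\emph{Step 1: decomposing $\Phi$.} Let $\Phi_{F,G}$ be spanned by the basis elements of $\Phi$ for which $\alpha_v$ is odd exactly when $v \in F$ and $\beta_l$ is odd exactly when $l \in G$. By~(\ref{eq:delta}), $\Phi$ is the direct sum of the subcomplexes $\Phi_{F,G}$. Let $x^F$ and $y^G$ be the squarefree monomials with supports $F$ and $G$. Since $\kk$ is perfect, the rule
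\[ c \, x^\alpha y^\beta \, {\bf e} \ \longmapsto \ c^2 \, x^F y^G x^{2\alpha} y^{2\beta} \, {\bf e} \otimes {\bf e} \qquad (c \in \kk) \]
defines an additive bijection $P^F_{a',b'}(M) \to \Phi_{F,G}$. It carries $\partial$ to $\delta$, so
\begin{equation} \label{eq:frob}
H^q(\Phi_{F,G}) \ \cong \ H^{q - |F|/2} (P^F_{a',b'}(M)).
\end{equation}
For $F = G = \varnothing$, this bijection is the map $u \mapsto \pi(u \otimes u)$. Thus, that map embeds $P_{a,b}(M)$ in $\Phi$ as a direct summand.

\emph{Step 2: passing to links.} We show that $H^q(\Phi_{F,G}) = 0$ for $q \le p-2$. Let $\Gamma' = \lk_\Gamma(F)$ and $p' = q - |F|/2$. We may assume that $p' \ge 0$. The numbers $(d-|F|, \, a'-|F|, \, b', \, p')$ satisfy~(\ref{eq:range}) in place of $(d,a,b,p)$; for the last inequality, note that $2b' \le 2b+m \le N - mp'$. By induction, the complex $P_{a'-|F|,b'}(M')$ of $\Gamma'$ is exact in degree $p'$, for some module $M'$ which is admissible for $\Gamma'$.

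Choose an injection $k: F \to \{0,1,\dots,d\}$. If $F$ has an interior vertex, we require that $k$ send one such vertex to $0$. Otherwise, we require that $k$ avoid $0$. Use the remaining $\eta$'s, in increasing order, as those of $\Gamma'$. Since $\Gamma'$ is an induced subcomplex, its algebra $T'$ becomes a subalgebra of $T$. Let $\mu' \in T'_1 \otimes {\rm End}(M')$ be the element defined by $M'$. Then,
\[ \mu' \, + \, \sum_{v \in F} x_v \eta_{k(v)} \otimes 1 \ \in \ T_1 \otimes {\rm End}(M') \]
has square zero, so it makes $M'$ a $U$-module. This module is admissible, because the new generators act as scalars.

Taking all weights together, $P^F(M')$ is the tensor product of the complex $P(M')$ of $\Gamma'$ with the complexes
\[ \FF[x_v] \ \xrightarrow{\ x_v \eta_{k(v)} \ } \ \eta_{k(v)} \FF[x_v] \qquad (v \in F). \]
Indeed, the condition involving $\eta_0$ is vacuous if $F$ is interior, and is the corresponding condition for $\Gamma'$ otherwise. Each of the displayed complexes has cohomology spanned by $\eta_{k(v)}$, which has degree zero and weight $(1,0)$. Therefore, $H^{p'}(P^F_{a',b'}(M')) = 0$. By~(\ref{eq:PC}) and Lemma~\ref{lem:generic}~(b) the same holds for $M$, and~(\ref{eq:frob}) gives $H^q(\Phi_{F,G}) = 0$.

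\emph{Step 3: squaring a cocycle.} Let $u \in P_{a,b}(M)$ be a cocycle of degree $p$. Since $2p < d+m$, Lemma~\ref{lem:square} provides integers $1 = r_0 < r_1 < \cdots < r_{2p+1}$ such that each map $Q(M_{r_{j+1}}) \to Q(M_{r_j})$ is zero on cohomology in degrees at most $2p$. By~(\ref{eq:PC}) and Lemma~\ref{lem:generic}~(c), $u$ lifts to a cocycle $\tilde u$ with coefficients in $M_{r_{2p+1}}$.

The element $\tilde u \otimes \tilde u$ is an invariant cocycle. Its image one level down equals $\partial_Q c_1$ for some $c_1$. Then $(1+\tau)c_1$ is an invariant cocycle, whose image one level further down equals $\partial_Q c_2$, and so on. After $2p+1$ steps we have a solution of~(\ref{eq:chain}) in $Q(M)$. By Step~2 and Lemma~\ref{lem:descent}, $\pi(u \otimes u)$ is a coboundary in $\Phi$. By Step~1, $u$ is a coboundary in $P_{a,b}(M)$.
\qed

\section{Inequalities for $\gamma$-vectors}
\label{sec:ineq}

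This section derives the upper bound~(\ref{eq:upper}) and the applications of Theorem~\ref{thm:main} to nested triangulations.

\begin{corollary} \label{cor:upper}
Let $\Delta$ be a flag homology sphere and set $\gamma_i = \gamma_i(\Delta)$.
\begin{itemize}
\item[(a)] We have $\gamma(\Delta) \ge \gamma(\lk_\Delta(F)) \ge 0$ for every $F \in \Delta$.
\item[(b)] We have $(i+1)\gamma_{i+1} \le (\gamma_1 + 4i)\gamma_i$ for every $i \ge 0$. In particular,~{\rm (\ref{eq:upper})} holds, and $\gamma_i = 0$ implies $\gamma_j = 0$ for all $j > i$.
\end{itemize}
\end{corollary}

\begin{proof}
Part (a) follows by taking links of one vertex at a time, since the link of a facet has $\gamma$-vector $(1)$. For (b), let $\Delta$ have dimension $d-1$, so that it has $\gamma_1 + 2d$ vertices. We may assume that $i \le (d-1)/2$, in which case
\[ \sum_v \gamma_i(\lk_\Delta(v)) \ = \ (i+1)\gamma_{i+1} + (2d-4i)\gamma_i; \]
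see \cite[Section~2.4]{NZ26}. By (a), the left-hand side is at most $(\gamma_1+2d)\gamma_i$.
\end{proof}

Let $\Delta'$ be a geometric triangulation of a simplicial complex $\Delta$, and write $\Delta'_F$ for its restriction to $F \in \Delta$. The \emph{carrier} of a face of $\Delta'$ is the smallest face of $\Delta$ which contains it. Recall that $\Delta'$ is nested if the carriers of the endpoints of each edge are comparable. Examples are the barycentric subdivisions of all polyhedral subdivisions of $\Delta$, together with all their refinements.

The local $h$-polynomials $\ell_F(\Delta'_F,t) = \sum_{E \subseteq F} (-1)^{|F \sm E|} h(\Delta'_E,t)$ satisfy
\begin{equation} \label{eq:locality}
h(\Delta',t) \ = \ \sum_{F \in \Delta} \ell_F(\Delta'_F,t) \, h(\lk_\Delta(F),t)
\end{equation}
for pure $\Delta$ \cite[Theorem~3.2]{Sta92}, as well as
\begin{equation} \label{eq:KMS}
\ell_F(\Delta'_F,t) \ = \ \sum_{E \subseteq F} \theta(\Delta'_E,t) \, d_{|F \sm E|}(t)
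\end{equation}
\cite[Theorem~4.4]{KMS19}. Here $d_n(t)$ is the $n$th derangement polynomial, which is $\gamma$-positive with center $n/2$; see \cite[Section~2.1.4]{Ath18}. The use of~(\ref{eq:KMS}) in the next proof follows \cite{Ath22, KMS19}.

\begin{corollary} \label{cor:local}
Let $\Delta'$ be a nested flag triangulation of $\Delta$.
\begin{itemize}
\item[(a)] For every $F \in \Delta$, the polynomials $\ell_F(\Delta'_F,t)$ and $\ell_F(\Delta'_F,t) - d_{|F|}(t)$ are $\gamma$-positive with center $|F|/2$.
\item[(b)] If $\Delta$ is a flag homology sphere, then $\gamma(\Delta') \ge \gamma(\Delta)$.
\end{itemize}
\end{corollary}

\begin{proof}
The carriers of the vertices of a nonempty face of $\Delta'$ form a chain, and the largest of them is the carrier of that face. Hence, $\Delta'_E$ has induced boundary for every nonempty $E \in \Delta$. It is also flag, being an induced subcomplex of $\Delta'$. Part (a) now follows from Theorem~\ref{thm:main} and~(\ref{eq:KMS}), where $E = \varnothing$ contributes $d_{|F|}(t)$. Part (b) follows from (a), Corollary~\ref{cor:upper}~(a) and~(\ref{eq:locality}), where $F = \varnothing$ contributes $h(\Delta,t)$.
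\end{proof}

\begin{remark}
We have not proven the conjectures of \cite{Ath12, PRW08} for flag triangulations which are not nested. The natural extension of our argument would use one variable like $\eta_0$ for each facet of the simplex, but the resulting algebra $T$ need not be generated in degree one. This should be compared with the failure of Lefschetz properties for local face modules in positive characteristic, found by Larson and Stapledon~\cite{LS25}.
\end{remark}

\section{Instances of the equivariant Gal phenomenon}
\label{sec:equiv}

This section combines the preceding results with those of \cite{Ath20, SW20}. Let $\Delta$ be either the complex of a complete simplicial fan in $\RR^d$, or a triangulation of the simplex $\Sigma_d$ spanned by the unit coordinate vectors. Suppose that a finite group $G$ of orthogonal transformations permutes the vertices and faces of $\Delta$. The linear functions on $\RR^d$ give a system of parameters for the face ring $\CC[\Delta]$, and the quotient $\CC(\Delta)$ is a graded $G$-representation. For a triangulation of $\Sigma_d$, the \emph{local face module} $L(\Delta) \subseteq \CC(\Delta)$ is spanned by the monomials supported on interior faces. Its Hilbert series is the local $h$-polynomial \cite[Section~4]{Sta92}.

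The \emph{equivariant Gal phenomenon} holds for a complete fan if $\sum_j \CC(\Delta)_j \, t^j$ can be written as $\sum_i M_i \, t^i(1+t)^{d-2i}$, with non-virtual $G$-representations $M_i$. The \emph{local} phenomenon is the same statement for $L(\Delta)$. The action is \emph{proper} if every face fixed by some $w \in G$ is fixed by $w$ pointwise. These faces then form a subcomplex $\Delta^w$, and the graded trace of $w$ on $\CC(\Delta)$ equals
\begin{equation} \label{eq:trace}
\det(1-tw) \, \Hilb(\CC[\Delta^w],t);
\end{equation}
see \cite[Section~1]{Ste94}.

\begin{proposition}
The equivariant Gal phenomenon holds for every complete flag simplicial fan on which a group generated by one reflection acts properly.
\end{proposition}

\begin{proof}
Let $s$ be the reflection. By properness, $\Delta^s$ subdivides the mirror, so it is an equator. By~(\ref{eq:trace}), the two irreducible representations occur with graded multiplicities $\frac12 \left( h(\Delta,t) \pm (1+t)h(\Delta^s,t) \right)$. Both are $\gamma$-positive by Theorem~\ref{thm:main} and Corollary~\ref{cor:upper}~(a).
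\end{proof}

Now let $\Delta$ be either the Coxeter complex $\Cox(G)$ of a finite reflection group $G$, or the barycentric subdivision $\Gamma_d$ of $\Sigma_d$ with $G = \fS_d$. Let $\Delta'$ be a $G$-invariant triangulation of $\Delta$. Both actions are proper, and $(\Delta')^w$ triangulates the pure complex $\Delta^w$. Apply~(\ref{eq:locality}) to this triangulation and substitute in~(\ref{eq:trace}). Since $w$ acts trivially on the span of each $F \in \Delta^w$, the formula for induced characters gives
\begin{equation} \label{eq:induce}
\CC(\Delta') \ \cong_G \ \sum_F \, \ell_F(\Delta'_F,t) \cdot \CC(\lk_\Delta(F)) \uparrow^G_{G_F}.
\end{equation}
Here $F$ runs through the faces of a fixed facet of $\Delta$, powers of $t$ shift degrees, and the stabilizer $G_F$ acts on the link in $\RR^d/{\rm span}(F)$.

\begin{proposition}
Let $G$ be a Coxeter group of type $A$ or $B$. The equivariant Gal phenomenon holds for every $G$-invariant nested flag triangulation of $\Cox(G)$.
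\end{proposition}

\begin{proof}
The link of $F$ is $\Cox(G_F)$, which is a join of Coxeter complexes of types $A$ and $B$. These exhibit the phenomenon by \cite[Corollary~5.4]{SW20} and \cite[Section~6]{Ath20}. Since non-virtual representations are preserved by tensor products and induction, the result follows from~(\ref{eq:induce}) and Corollary~\ref{cor:local}~(a).
\end{proof}

\begin{proposition}
Let $\Gamma$ be an $\fS_n$-invariant nested flag triangulation of $\Gamma_n$. Viewed as a triangulation of $\Sigma_n$, it satisfies the local equivariant Gal phenomenon.
\end{proposition}

\begin{proof}
Denote by $\ch$ the graded Frobenius characteristic, and set $A_j = \ch \, \CC(\Cox(\fS_j))$ and $D_j = \ch \, L(\Gamma_j)$. By Gessel's identities, proven in \cite[Section~4]{Ath20}, these are Schur $\gamma$-positive with centers $(j-1)/2$ and $j/2$, respectively; see \cite[Sections~5--6]{Ath20}.

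Let $\Gamma|_j$ be the restriction of $\Gamma$ to $\Sigma_j$. We first recall why
\begin{equation} \label{eq:CL}
\ch \, \CC(\Gamma) \ = \ \sum_{j=0}^n \, \ch \, L(\Gamma|_j) \cdot h_{n-j},
\end{equation}
where $h_{n-j}$ is a complete homogeneous symmetric function. Filter $\CC(\Gamma)$ by the spans of the monomials whose carrier in $\Sigma_n$ has at least $j$ vertices. Restriction maps the $j$th quotient equivariantly onto the direct sum of the local face modules of the faces of $\Sigma_n$ with $j$ vertices. By~(\ref{eq:locality}) the total dimensions agree, so these maps are isomorphisms.

The faces $F$ of a fixed facet of $\Gamma_n$ are the chains
\[ [a_1] \subset [a_1+a_2] \subset \cdots \subset [a_1 + \cdots + a_k], \]
where $[j] = \{1,\dots,j\}$, the integers $a_1,\dots,a_k$ are positive and $a_0 := n - a_1 - \cdots - a_k \ge 0$. The link of $F$ is the join of $\Cox(\fS_{a_1}),\dots,\Cox(\fS_{a_k})$ and $\Gamma_{a_0}$. Thus,~(\ref{eq:induce}) becomes
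\[ \ch \, \CC(\Gamma) \ = \ \sum_F \ell_F(\Gamma_F,t) \, A_{a_1} \cdots A_{a_k} \cdot \ch \, \CC(\Gamma_{a_0}). \]
Applying~(\ref{eq:CL}) to $\Gamma$ and to $\Gamma_{a_0}$, and using induction on $n$, we get
\[ \ch \, L(\Gamma) \ = \ \sum_F \ell_F(\Gamma_F,t) \, A_{a_1} \cdots A_{a_k} D_{a_0}. \]
By Corollary~\ref{cor:local}~(a), every summand is Schur $\gamma$-positive, with center
\[ \frac{k}{2} \, + \, \sum_{j=1}^k \frac{a_j-1}{2} \, + \, \frac{a_0}{2} \ = \ \frac{n}{2}. \qedhere \]
\end{proof}

\end{document}
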